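# Dimension and rectifiability of super Ricci flows through singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study super Ricci flows whose underlying space may collapse and expand without restriction. They are defined by a convexity property of the heat flow which requires no distance, no reference measure and no curvature bound. The class contains all limits, collapsed or not, of smooth super Ricci flows of a fixed dimension, and the diffusive limits of super Ricci flows on weighted graphs. We prove that at almost every time the dimension is constant in space. If it is bounded, almost every time slice is rectifiable, with almost isometric Euclidean charts. The dimension can be any bounded lower semicontinuous integer-valued function of time, and its constancy in space can fail on a Cantor set of times.

## 1. Introduction

This paper describes the geometry of a super Ricci flow that is allowed to pass through arbitrary singularities. The central question is how its dimension can change.

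A family of Riemannian metrics on a closed manifold is a super Ricci flow if $\partial_tg_t\ge-2\operatorname{Ric}_{g_t}$. McCann and Topping [MT] characterized this inequality through the heat flow. Sturm [St] and Kopfer and Sturm [KS] extended it to metric measure structures on a fixed space.

Two theories allow the space itself to change. Erbar and Kopfer [EK] defined super Ricci flows on weighted graphs whose vertices collapse and spawn, and proposed them as a model for singular flows in the continuum. Bamler [B1] proved that every pointed sequence of $n$-dimensional super Ricci flows subconverges to a so-called metric flow.

It is not evident that limits in either theory resemble manifolds. A super Ricci flow may expand at any speed, so every Riemannian metric occurs as a time slice. We show that almost every slice of a finite-dimensional limit is nevertheless Euclidean almost everywhere, of a single dimension. In particular, a collapse which lasts for a positive time must affect the whole space.

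### 1.1. Weak super Ricci flows

Let $P_{t,s}$ be the heat propagator of a smooth family of metrics and let $u$ solve the heat equation. Bochner's formula gives
$$\frac{d^2}{dr^2}P_{t,r}(u_r^2)=4P_{t,r}\Big(|\operatorname{Hess}u|^2+\big(\operatorname{Ric}+\tfrac12\partial_rg\big)(\nabla u,\nabla u)\Big).$$
The family is a super Ricci flow exactly when all these functions of $r$ are convex. This is the gradient estimate $|\nabla P_{t,s}f|^2\le P_{t,s}|\nabla f|^2$, written without gradients.

A *space-time* over $I=(0,T)$ consists of Polish spaces $\mathcal X_t$ and Markov kernels $\nu_{x;s}\in\mathcal P(\mathcal X_s)$, for $x\in\mathcal X_t$ and $s\le t$. Put
$$P_{t,s}f(x)=\int f\,d\nu_{x;s},\qquad \operatorname{Var}_{t,s}(f)=P_{t,s}(f^2)-(P_{t,s}f)^2 .$$
We require that $P_{t,s}$ preserves bounded continuous functions, that $P_{t,t}=\mathrm{id}$ and $P_{t,s}=P_{t,r}P_{r,s}$, and that
$$P_{t,r}\operatorname{Var}_{r,s}(f)\to0\quad\text{pointwise as }r\downarrow s\tag{1.1}$$
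for bounded Borel $f$. The *heat flow* started from such an $f$ at time $s$ is $u_t=P_{t,s}f$, $t>s$. We call it continuous if $f$ is.

**Definition 1.1.** A space-time is a *weak super Ricci flow* if there is a constant $C$ such that, for all heat flows $u=P_{\cdot,s}f$ and all $x\in\mathcal X_t$, $t>s$:

- (I) the function $r\mapsto P_{t,r}(u_r^2)(x)$ is convex on $(s,t]$;
- (II) $\int|u_r-u_t(x)|^4\,d\nu_{x;r}\le C\|f\|_\infty^4\big(\frac{t-r}{r-s}\big)^2$ for $s<r<t$.

Condition (II) excludes jumps. The geometry is recovered from the carré du champ
$$\Gamma(u)(x)=\lim_{r\uparrow t}\frac{\operatorname{Var}_{t,r}(u_r)(x)}{2(t-r)},\qquad x\in\mathcal X_t.\tag{1.2}$$
For a tuple $u=(u^1,\dots,u^m)$ of heat flows, $\Gamma(u)$ denotes the Gram matrix $(\Gamma(u^i,u^j))$. The *dimension* $\dim(x)$ is the supremum of the ranks of these matrices at $x$.

A *test function at time $t$* is a function $F(u)$, with $F$ smooth and $u$ a tuple of heat flows started before $t$. The *intrinsic distance*, a pseudo-distance with values in $[0,\infty]$, is
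$$d_t(x,y)=\sup\{f(x)-f(y):\ f\text{ a continuous test function},\ \Gamma(f)\le1\text{ on }\mathcal X_t\}.$$
On a smooth flow these are the usual notions.

### 1.2. Main results

Fix a weak super Ricci flow and a point $x_0\in\mathcal X_{t_0}$, and put $\mu_t=\nu_{x_0;t}$.

**Theorem 1.2.** *There is a lower semicontinuous function $k:(0,t_0)\to\{0,1,\dots,\infty\}$ such that, for a.e. $t$, we have $\dim=k(t)$ at $\mu_t$-a.e. point of $\mathcal X_t$.*

**Theorem 1.3.** *Suppose that $k$ is bounded. For a.e. $t$ and every $\varepsilon>0$, countably many compact sets $E$ cover $\mu_t$-almost all of $\mathcal X_t$, each with the following property. There is a $(1+\varepsilon)$-bi-Lipschitz embedding $(E,d_t)\to\mathbb R^{k(t)}$ under which the image of $\mu_t|_E$ is absolutely continuous.*

Our third result shows that these theorems apply to limits in both theories above. The notions of convergence are stated in Section 6.

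**Theorem 1.4.**

1. *Every $\mathbb F$-limit of super Ricci flows on closed $n$-manifolds is a weak super Ricci flow with $k\le n$. Theorem 1.3 also holds for the limit distances.*
2. *Every diffusive limit of super Ricci flows on weighted graphs is a weak super Ricci flow. If the graphs have degree at most $n$, then $k\le n$.*

In the second part only the heat propagators are assumed to converge, and the number of singular times may be unbounded. Section 5 shows that lower semicontinuity is the only restriction on a bounded $k$, and that exceptional times do occur.

We briefly describe the proofs. Convexity makes $P\Gamma(f)-\Gamma(Pf)$ a non-negative quadratic form. By Cauchy–Schwarz, differentiation along the gradient of a heat flow therefore almost commutes with the propagator. We construct a minimization problem whose value detects the dimension. The commutation turns the derivative of this value into a first variation, which vanishes at minimizers. This yields Theorem 1.2.

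For Theorem 1.3 we show that $k$ independent heat flows carry almost all the Fisher information of the heat kernel. The kernel is then close to a Gaussian measure on a graph over $\mathbb R^k$. The errors caused by nearby times of larger dimension are summed by a Marcinkiewicz integral.

### 1.3. Connection to the literature

For limits of manifolds with a lower Ricci bound, rectifiability is due to Cheeger and Colding [CC], and constancy of dimension to Colding and Naber [CN]. Mondino and Naber [MN] and Bruè and Semola [BS] proved the corresponding results for $\mathrm{RCD}(K,N)$ spaces. See [Re] for a recent pointwise refinement. These proofs use a doubling reference measure, which is not available here.

The flows of [KS] have $\mathrm{RCD}(K,N)$ slices and log-Lipschitz distances by assumption, so their dimension cannot change. The article [E+] surveys this line of work. Bamler [B2] and Fang and Li [FL] obtain much stronger regularity for non-collapsed limits of Ricci flows, using Perelman's entropy. Its monotonicity fails for super Ricci flows. The consistency theorem of [EK] assumes convergence of entropies and transport distances to a flow on a fixed space.

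Several ideas are borrowed. Our dimension is a time-dependent form of the pointwise index of Kusuoka and Hino [Hi]. Transporting the dimension along gradient fields goes back to [CN, BS], and (2.5) plays the role of the commutator estimate in [AT]. Lemma 4.2 is a weak form of Bakry's self-improvement [Ba]. The freezing of coefficients in Lemma 4.4 is in the spirit of [FP].

### Organization

Section 2 develops the calculus. Theorems 1.2 and 1.3 are proved in Sections 3 and 4. Section 5 contains examples, and Section 6 proves Theorem 1.4.

## 2. Preliminaries on weak super Ricci flows

If $g$ is defined on several slices, $P_{t,r}g$ and $\operatorname{Var}_{t,r}(g)$ refer to its restriction to $\mathcal X_r$. For vectors, $\operatorname{Var}$ is the trace of the covariance matrix $\operatorname{Cov}$. Matrices carry the Hilbert–Schmidt norm, and repeated indices are summed.

### 2.1. The carré du champ

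Let $u=P_{\cdot,s}f$, with $u_s=f$. By (I), (II) and (1.1), the function $\phi(r)=P_{t,r}(u^2)(x)$ is convex and continuous on $[s,t]$. Hence the limit (1.2) is monotone, and
$$\Gamma(P_{t,s}f)\le\frac{\operatorname{Var}_{t,r}(P_{r,s}f)}{2(t-r)}\le\frac{\operatorname{Var}_{t,s}(f)}{2(t-s)},\qquad s\le r<t.\tag{2.1}$$
Since $\phi(q)-\phi(r)=P_{t,r}\operatorname{Var}_{r,q}(u)$, monotone convergence gives $P_{t,r}\Gamma(u)=-\frac12\phi'(r-)$. So $r\mapsto P_{t,r}\Gamma(u)$ is non-increasing and left-continuous on $(s,t]$, and
$$\operatorname{Var}_{t,r}(u)=2\int_r^tP_{t,q}\Gamma(u)\,dq.\tag{2.2}$$

**Lemma 2.1.** *Let $f=F(u)$ be a test function at time $s<t$. The limit (1.2) exists for $f$ and equals $F_iF_j\Gamma(u^i,u^j)$. Moreover,*
$$P_{t,s}f-f=\int_s^tP_{t,q}\big(F_{ij}(u)\Gamma(u^i,u^j)\big)dq,\tag{2.3}$$
$$\operatorname{Var}_{t,s}(f)\le2(t-s)P_{t,s}\Gamma(f).\tag{2.4}$$
*If $F$ also depends on time, (2.3) holds with $-\partial_qF$ added to the integrand.*

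*Proof.* On a time step of length $\sigma$, Taylor's formula and (II) give, uniformly,
$$\operatorname{Var}(f)=F_iF_j\operatorname{Cov}(u^i,u^j)+O(\sigma^{3/2}),\qquad Pf-f=\tfrac12F_{ij}\operatorname{Cov}(u^i,u^j)+O(\sigma^{3/2}).$$
The first identity gives the chain rule. Now insert (2.2). Moving the derivatives of $F$ inside $P$ costs another $O(\sigma^{3/2})$. Summing the second identity over a fine partition proves (2.3).

The first identity also gives $\operatorname{Var}_{s+\sigma,s}(f)\le2\sigma P_{s+\sigma,s}\Gamma(f)+O(\sigma^{3/2})$. By convexity, $\operatorname{Var}_{t,s}(f)/(t-s)\le P_{t,s+\sigma}\operatorname{Var}_{s+\sigma,s}(f)/\sigma$. Letting $\sigma\to0$ proves (2.4). ∎

By (2.1) and (2.4), the *defect*
$$\mathcal D_{t,s}(f,g)=P_{t,s}\Gamma(f,g)-\Gamma(P_{t,s}f,P_{t,s}g)$$
is a non-negative form on test functions at time $s$. Hence
$$|\mathcal D_{t,s}(f,g)|^2\le\mathcal D_{t,s}(f)\,P_{t,s}\Gamma(g).\tag{2.5}$$
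Monotonicity also gives $P_{t,r}\mathcal D_{r,q}(P_{q,s}f)\le\mathcal D_{t,s}(f)$ for $s<q<r\le t$.

### 2.2. The dimension

Let $T_x^*$ be the Hilbert space obtained from the test functions and the form $\Gamma(\cdot)(x)$. Write $df$ for the class of $f$. This space has dimension $\dim(x)$.

For each rational $s$, fix a countable subset of $C_b(\mathcal X_s)$ which is dense in $L^2$ of every probability measure. Let $\mathcal U$ be the rational span of the heat flows started from these functions. By (2.1), their differentials are dense in every $T_x^*$.

Equip $\bigsqcup_t\mathcal X_t$ with the $\sigma$-algebra generated by the functions $g=\eta(t)F(u)$. Here $\eta$ is continuous, with compact support in the time interval on which $u$ is defined. These functions are closed under products. For each of them, $P_{t,q}g(z)$ is measurable in $z$ and continuous in $q$, and
$$\int_{I'}\int P_{t,t-\sigma}|g-g(z)|^2(z)\,d\mu_t(z)\,dt\to0\qquad(\sigma\to0)$$
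for compact $I'\subset(0,t_0)$. Since $\mu_tP_{t,q}=\mu_q$, the monotone class theorem extends joint measurability and this convergence to all bounded measurable $g$.

In particular, $\Gamma(u)$ and $\dim$ are measurable. Apply the convergence to the indicators of the sets $\{\dim\le k\}$, average in $\sigma$, and pass to a subsequence. We obtain $\tau_i\downarrow0$ such that, for a.e. $t$ and $\mu_t$-a.e. $z$,
$$\frac1{\tau_i}\int_{t-\tau_i}^t\nu_{z;q}\big(\dim>\dim(z)\big)\,dq\to0.\tag{2.6}$$

### 2.3. Gram matrices

Let $u=(u^1,\dots,u^k)$ be started before $s$. Put
$$A=\Gamma(u),\qquad b=\operatorname{tr}A+|A|^2,\qquad\theta=P_{t,s}b-b\ \text{ on }\mathcal X_t,\ t\ge s.$$

**Lemma 2.2.** *For $s\le q\le t$ and $z\in\mathcal X_t$,*
$$\operatorname{tr}(P_{t,q}A-A)(z)+P_{t,q}|A-A(z)|^2(z)\le\theta(z),\qquad P_{t,q}\theta\le\theta.\tag{2.7}$$
*The function $\beta_u(t)=\int b\,d\mu_t$ is non-increasing. For fixed $z$, $\theta(z)\to0$ as $s\uparrow t$.*

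*Proof.* We have $0\le A\le P_{t,q}A$ as matrices, so $\langle A,P_{t,q}A\rangle\ge|A|^2$. The left side of the first inequality is therefore at most $P_{t,q}b-b$. Thus $b\le P_{t,q}b$ for all $q\le t$, which gives (2.7) and the monotonicity of $\beta_u$.

The heat flow $B=P_{\cdot,s}A$ dominates $A$, so $\limsup_{q\uparrow t}P_{t,q}|A|^2(z)\le|B(z)|^2$. By left-continuity, $B(z)\to A(z)$ as $s\uparrow t$. This proves the last claim. ∎

The next estimate says that gradients orthogonal to $du$ do not survive a time at which the dimension is at most $k$.

**Lemma 2.3.** *Let $s\le r\le q\le t$ with $r<t$, and let $z\in\mathcal X_t$ satisfy $\frac14\le A(z)\le4$. Let $f$ be a heat flow started before $r$, with $\Gamma(f)\le L^2$ at all times in $[r,t]$. Then, at $z$,*
$$P_{t,q}\Gamma(f)\le4|\Gamma(f,u)|^2+\frac{t-q}{t-r}P_{t,r}\Gamma(f)+C_kL^2\big(\theta^{1/4}+\nu_{z;q}(\dim>k)\big).$$

*Proof.* We may assume $\theta(z)\le1$, and we put $\epsilon=\theta(z)^{1/2}$. Replace $u$ by $A(z)^{-1/2}u$, which accounts for the factor $4$. Then $A(z)=\mathrm{Id}$ and $P_{t,p}|A-\mathrm{Id}|\le C\epsilon$ for $p\in[r,t]$.

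Put $a=\Gamma(f,u)\in\mathbb R^k$. Everywhere, $|a|^2\le\Gamma(f)+L^2|A-\mathrm{Id}|$. Where $\dim\le k$, either $A$ is singular or $\Gamma(f)=a\cdot A^{-1}a$. In both cases $\Gamma(f)\le|a|^2+L^2|A-\mathrm{Id}|$.

By (2.5), $P_{t,p}|a-P_{p,r}a|^2\le CL^2\epsilon$ for $p=q$ and $p=t$. Together with (2.1) this gives
$$P_{t,q}|a|^2\le|P_{t,r}a|^2+\operatorname{Var}_{t,q}(P_{q,r}a)+CL^2\epsilon^{1/2}\le|a(z)|^2+\frac{t-q}{t-r}P_{t,r}|a|^2+CL^2\epsilon^{1/2}.$$
The two pointwise inequalities finish the proof. ∎

## 3. Constancy of the dimension

### 3.1. A functional which detects the dimension

Fix $m\ge1$ and put $\kappa=1/(10m)$, $R=10m$. Let $\zeta:\mathbb R^m\to[0,1]$ be smooth, compactly supported, and equal to $1$ on the ball of radius $R$. Put $\psi(y)=\zeta(y)\,y\otimes y$.

Fix $t<t_0$ and a small $\tau$, and let $r=t-\tau$. For $s<r$, $z\in\mathcal X_t$ and $f\in L^2(\nu_{z;s};\mathbb R^m)$, set $Z=P_{r,s}f$ and $\Sigma=P_{t,r}\psi(Z)$. Define
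$$J_s(f)=\tfrac12P_{t,s}|f|^2+\tfrac32|P_{t,s}f|^2-\operatorname{tr}\Sigma+|\Sigma-\mathrm{Id}|^2,\qquad M_s(z)=\inf_fJ_s(f)(z).$$
Equivalently,
$$J_s(f)=\big[\tfrac12\operatorname{Var}_{t,s}f-\operatorname{Var}_{t,r}Z\big]+\big[P_{t,r}|Z|^2-\operatorname{tr}\Sigma\big]+|P_{t,s}f|^2+|\Sigma-\mathrm{Id}|^2.\tag{3.1}$$

We record three properties, with constants depending only on $m$.

(a) We have $-C\le M_s\le m$. The differential $DJ_s$ is Lipschitz on $L^2(\nu_{z;s})$, so $\|DJ_s(f)\|^2\le C(J_s(f)-M_s)$.

(b) The infimum may be restricted to $|f|\le R_0$, for some $R_0=R_0(m)$. Indeed, suppose $J_s(f)\le m$, so that $\|f\|_2\le C$. Let $\bar f$ be the projection of $f$ onto the ball of radius $R_0$. Passing to $\bar f$ lowers the first term of $J_s$ by at least $R_0\|f-\bar f\|_1$. It changes the others by at most $C\|f-\bar f\|_1$.

For $|f|\le R_0$, the function $J_s(f)$ is a test function at time $t$, and $\Gamma(J_s(f))\le C/\tau$ by (2.1).

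(c) For $s<s'<r$,
$$J_{s'}(P_{s',s}f)=J_s(f)-\tfrac12P_{t,s'}\operatorname{Var}_{s',s}(f).\tag{3.2}$$
In particular, $M_s$ is non-increasing in $s$.

Put $s_-=t-(2+\kappa)\tau$ and $s_+=t-2\tau$.

**Lemma 3.1.** *If $\dim(z)\ge m$, then $M_{s_-}(z)<\frac15$ for small $\tau$. If $\dim(z)<m$ and (2.6) holds, then $M_{s_+}(z)>\frac13$ for $\tau=\tau_i$ and large $i$.*

*Proof.* In the first case choose $u$ with $A(z)=\mathrm{Id}_m$, and take $f=(u-u(z))/\sqrt{2\tau}$ at time $s_-$. Then $P_{t,s_-}f=0$ at $z$. By (2.2),
$$\operatorname{Var}f\to(2+\kappa)m,\qquad\operatorname{Cov}Z\to\mathrm{Id}.$$
By (2.3), (II) and Lemma 2.2,
$$P_{t,r}|u-u(z)|^4\le12\int_r^tP_{t,q}\big(|u-u(z)|^2\operatorname{tr}A\big)dq=12m^2\tau^2+o(\tau^2).$$
So the non-negative matrix $\operatorname{Cov}Z-\Sigma$ has trace at most $3m^2/R^2+o(1)$. By (3.1), $\limsup J_{s_-}(f)\le\frac1{20}+\frac3{100}+(\frac3{100})^2<\frac15$.

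In the second case let $k=\dim(z)$, and choose $u$ with $A(z)=\mathrm{Id}_k$. Let $|f|\le R_0$ on $\mathcal X_{s_+}$. Since $k<m$, there is a unit vector $e$ such that $g=P_{\cdot,s_+}(e\cdot f)$ satisfies $\Gamma(g,u)(z)=0$.

Integrate Lemma 2.3 over $q\in[r,t]$, with $L^2=R_0^2/\tau$. Uniformly in $f$, we get
$$\operatorname{Var}_{t,r}(g)\le\tau P_{t,r}\Gamma(g)+o(1).$$
On the other hand, (2.2) gives $\operatorname{Var}_{t,s_+}(e\cdot f)\ge\operatorname{Var}_{t,r}(g)+2\tau P_{t,r}\Gamma(g)$. So the direction $e$ contributes at least $\frac12\operatorname{Var}_{t,r}(g)-o(1)$ to the first bracket of (3.1). The other directions contribute non-negatively by (2.1), and the second bracket is non-negative.

Finally, $\lambda=e\cdot\Sigma e$ is at most $\operatorname{Var}_{t,r}(g)+|P_{t,s_+}f|^2$. Thus
$$J_{s_+}(f)\ge\tfrac\lambda2+(\lambda-1)^2-o(1)\ge\tfrac7{16}-o(1).\qquad∎$$

### 3.2. Invariance along gradients

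**Lemma 3.2.** *Let $s<s'=s+\sigma<r$ and $E_\sigma=1+(M_s-M_{s'})/\sigma$. Let $h$ be a test function at time $s$ and $v=P_{\cdot,s}h$. If $|f|\le R_0$ and $J_s(f)(z)\le M_s(z)+\sigma$, then at $z$*
$$|\Gamma(v,J_s(f))|\le C\big(\mathcal D_{t,s}(h)E_\sigma\big)^{1/2}+C'\sigma^{1/2}E_\sigma.\tag{3.3}$$
*Here $C$ depends only on $m$, and $C'$ only on $m,h,\tau$.*

*Proof.* Let $\tilde f=P_{s',s}f$, a test function at time $s'$. By (3.2) and (2.1),
$$P_{t,s'}\operatorname{Var}_{s',s}f\le2\sigma E_\sigma,\qquad P_{t,s'}\operatorname{tr}\Gamma(\tilde f)\le E_\sigma,\qquad J_{s'}(\tilde f)-M_{s'}\le\sigma E_\sigma .$$
Since $0\le\operatorname{Var}_{s',s}f\le R_0^2$, the first bound and (2.1) give $\Gamma(J_s(f)-J_{s'}(\tilde f))\le C\sigma E_\sigma/\tau$. It therefore suffices to estimate $\Gamma(v,J_{s'}(\tilde f))$.

Put $w=\Gamma(v,\tilde f)$ on $\mathcal X_{s'}$ and $\delta=(\mathcal D_{t,s}(h)E_\sigma)^{1/2}$. The chain rule and (2.5) give
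$$\Gamma(v,P_{t,s'}\tilde f)=P_{t,s'}w+O(\delta),\qquad\Gamma(v,P_{t,s'}|\tilde f|^2)=2P_{t,s'}(\tilde f\cdot w)+O(\delta).$$
Using (2.5) first on $[r,t]$ and then on $[s',r]$, we also get
$$\Gamma(v,\Sigma)=P_{t,r}\big(D\psi(Z)\Gamma(v,Z)\big)+O(\delta)=P_{t,r}\big(D\psi(Z)P_{r,s'}w\big)+O(\delta).$$
The three main terms are the derivatives of the corresponding expressions in the direction $w$. Hence
$$\Gamma(v,J_{s'}(\tilde f))=DJ_{s'}(\tilde f)[w]+O(\delta).$$
Now $\|w\|_2^2\le\|\Gamma(h)\|_\infty E_\sigma$, and $\|DJ_{s'}(\tilde f)\|^2\le C\sigma E_\sigma$ by (a). ∎

### 3.3. Proof of Theorem 1.2

**Step 1: Choice of the time.** Fix $t_1<t_0$ and $g\in L^2(\mu_{t_1})$ with mean zero. For $t<t_1$ put
$$\Lambda_t(f)=\int g\,P_{t_1,t}f\,d\mu_{t_1},\qquad\mathcal E_t(f)=\int\Gamma(f)\,d\mu_t,\qquad N(t)=\sup_f\big(2\Lambda_t(f)-\mathcal E_t(f)\big).$$
The supremum runs over test functions at time $t$. It is finite by (2.4) at $x_0$. It is non-decreasing in $t$ because $\mathcal D\ge0$.

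Let $t$ be a time at which $N$ is differentiable and (2.6) holds $\mu_t$-a.e. We claim that
$$\Lambda_t(1_{\{\dim\ge m\}})=0.\tag{3.4}$$
Constants $C$ may now depend on $m,g,t$, but not on $\tau$.

**Step 2: Choice of the gradient field.** Let $\tau=\tau_i$, and let $\Omega\subset\mathcal X_t$ be the complement of
$$\{\dim\ge m,\ M_{s_-}<\tfrac15\}\cup\{\dim<m,\ M_{s_+}>\tfrac13\}.$$
By Lemma 3.1, $\mu_t(\Omega)\to0$ as $i\to\infty$. The function $s\mapsto\int_\Omega M_s\,d\mu_t$ is monotone, with oscillation at most $C\mu_t(\Omega)$. So some $s\in(s_-,s_+)$ satisfies
$$\limsup_{\sigma\to0}\int_\Omega E_\sigma\,d\mu_t\le C\mu_t(\Omega)/\tau.\tag{3.5}$$

Choose a test function $h$ at time $s$ with $2\Lambda_s(h)-\mathcal E_s(h)\ge N(s)-\tau$, and let $v=P_{t,s}h$. Then
$$N(t)\ge2\Lambda_t(v)-\mathcal E_t(v)\ge N(s)-\tau+\int\mathcal D_{t,s}(h)\,d\mu_t .$$
Since $N(t)-N(s)\le C\tau$, the defect is small and $v$ is within $C\tau$ of maximizing. Varying $v$, we find for all test functions $f$ at time $t$
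$$\int\mathcal D_{t,s}(h)\,d\mu_t\le C\tau,\qquad|\Lambda_t(f)-\mathcal E_t(v,f)|^2\le C\tau\,\mathcal E_t(f).\tag{3.6}$$

**Step 3: Proof of (3.4).** By (b), there are $f_1,f_2,\dots$ with $|f_j|\le R_0$ and $M_s=\inf_jJ_s(f_j)$ everywhere. The test functions
$$M^l=-\frac1l\log\sum_{j\le l}e^{-lJ_s(f_j)}$$
converge pointwise to $M_s$. Each $dM^l$ is a convex combination of the $dJ_s(f_j)$. At any point, the total weight of the indices with $J_s(f_j)>M_s+\sigma$ tends to zero. Hence $\Gamma(M^l)\le C/\tau$, and $\limsup_l|\Gamma(v,M^l)|$ is bounded by the right side of (3.3).

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac15]$ and to $0$ on $[\frac13,\infty)$. Outside $\Omega$ we have $\chi(M_s)=1_{\{\dim\ge m\}}$ and $\chi'(M_s)=0$. Therefore
$$\limsup_l\mathcal E_t(\chi(M^l))\le C\mu_t(\Omega)/\tau.$$
Integrate (3.3) over $\Omega$ and let $\sigma\to0$. With (3.5) and (3.6), this gives
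$$\limsup_l|\mathcal E_t(v,\chi(M^l))|\le C\mu_t(\Omega)^{1/2}.$$
By (3.6), $|\Lambda_t(\chi(M_s))|\le C\mu_t(\Omega)^{1/2}$. Letting $i\to\infty$ proves (3.4).

**Step 4: Constancy.** For a.e. $t$, (3.4) holds for all $m$, all rational $t_1\in(t,t_0)$, and a countable dense set of $g$. Then $P_{t_1,t}1_{\{\dim\ge m\}}$ is $\mu_{t_1}$-a.e. constant. Let $t_1\downarrow t$. By (1.1), $1_{\{\dim\ge m\}}$ has variance zero under $\mu_t$. So $\dim$ is $\mu_t$-a.e. equal to a constant $k(t)$.

**Step 5: Semicontinuity.** Let $t$ be such a time, with $k(t)\ge m$. Discarding countably many times, assume that $\beta_u$ is continuous at $t$ for all tuples from $\mathcal U$ started before $t$. Some $m$-tuple has $\det A>0$ on a set of positive $\mu_t$-measure. By (2.7), the same holds at all nearby times. So $\{k\ge m\}$ agrees with an open set $U_m$ up to a null set, and $k=\sum_m1_{U_m}$ a.e. ∎

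## 4. Rectifiability

Throughout this section $k(t)\le n$ for a.e. $t$. We prove Theorem 1.3 for a class of distances. Call a pseudo-distance $d$ on $\mathcal X_s$ *adapted* if:

- (A1) $d(x,y)=\sup_{f\in\mathcal F}|f(x)-f(y)|$ for a family $\mathcal F\subset C_b(\mathcal X_s)$ whose members satisfy $P_{t,s}e^{\lambda f}\le e^{\lambda P_{t,s}f+\lambda^2(t-s)}$ for all $t>s$ and $\lambda\in\mathbb R$;
- (A2) every continuous heat flow $u$ started before $s$ is $d$-Lipschitz, with slope at most $\Gamma(u)^{1/2}$ at each point.

By the Lindelöf property, $\mathcal F$ may be taken countable.

**Lemma 4.1.** *The intrinsic distance is adapted.*

*Proof.* If $\Gamma(f)\le1$, then $\Gamma(P_{\cdot,s}f)\le1$. So (A1) follows from (2.3), Gronwall's lemma and (1.1).

Continuous test functions are Lipschitz by definition. Suppose $\Gamma(u)(x)<1$. Choose $r<s$ such that the test function $V=\operatorname{Var}_{s,r}(u)/(2(s-r))$ satisfies $V(x)<1$, and recall that $V\ge\Gamma(u)$. Let $\chi$ be a smooth cutoff, equal to $1$ near $V(x)$ and compactly supported in $(-\infty,1)$. For small $\delta$, the function $f=\chi(V)\,\delta\sin((u-u(x))/\delta)$ has $\Gamma(f)\le1$. Hence the slope of $u$ at $x$ is at most $1$. Scaling gives (A2). ∎

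### 4.1. Fisher information

**Lemma 4.2.** *For Borel $B\subset\mathcal X_s$ we have $(t-s)\Gamma(P_{t,s}1_B)\le(P_{t,s}1_B)^{8/7}$.*

*Proof.* Let $v=P_{\cdot,s}(1_B+\varepsilon)$ and $G=\Gamma(v)$. We work at times $\ge s_0>s$, with constants depending on $\varepsilon$ and $s_0$.

Consider a step from a point $x\in\mathcal X_p$ to the time $r=p-\sigma$, and form $\theta$ from $v$ with base time $r$. Put
$$w=v-v(x),\qquad D=P_{p,r}G-G,\qquad c=P_{p,r}(wG),\qquad e=\sigma^{1/4}(\sigma+\theta),$$
where the last three are evaluated at $x$.

Let $q\in[r,p]$. By (2.1), the form $\frac{p-q}\sigma\operatorname{Cov}_{p,r}-\operatorname{Cov}_{p,q}(P_{q,r}\cdot,P_{q,r}\cdot)$ is non-negative. It is at most $2\sigma\theta$ on $w$ and at most $\theta$ on $G$. The function $P_{q,r}G-G$ is bounded and non-negative, with mean at most $\theta$. Cauchy–Schwarz for this form, Hölder's inequality and (II) therefore give
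$$P_{p,q}(wG)=\tfrac{p-q}\sigma\,c+O(\sigma^{1/2}\theta^{3/4})=\tfrac{p-q}\sigma\,c+O(e).$$
By (2.3), $P_{p,r}w^3=3\sigma c+O(\sigma e)$. By (2.7), $P_{p,r}(w^2G)=2\sigma G^2+O(\sigma\theta^{1/2})$.

The form $\Pi=P_{p,r}\Gamma-\operatorname{Cov}_{p,r}/(2\sigma)$ is non-negative by (2.4), and
$$\Pi(w)\le D,\qquad\Pi(w^2)\le4P_{p,r}(w^2G),\qquad\Pi(w,w^2)=\tfrac c2+O(e).$$
Thus $|c|\le G\sqrt{32\sigma D}+O(e)$. Taylor's formula gives, with $\gamma=\frac17$,
$$P_{p,r}(Gv^{-\gamma})=v^{-\gamma}\Big(G+D-\frac{\gamma c}v+\gamma(\gamma+1)\frac{\sigma G^2}{v^2}\Big)+O(e)\ge Gv^{-\gamma}-Ce,$$
because $8\gamma^2=\gamma(\gamma+1)$.

Sum over a partition of mesh $\sigma\to0$. The terms $\theta$ telescope, so $Gv^{-\gamma}\le P_{t,q}(Gv^{-\gamma})$ for $s_0\le q\le t$. Now (2.3), applied to $v^{2-\gamma}$, and Jensen's inequality give
$$(t-s_0)Gv^{-\gamma}\le P_{t,s}(1_B+\varepsilon)^{2-\gamma}.$$
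Let $s_0\downarrow s$ and $\varepsilon\downarrow0$. ∎

Fix $s$ and write $\nu_y=\nu_{y;s}$. Let $y\in\mathcal X_t$, $\tau=t-s$, and let $\xi\in T_y^*$ be a unit vector. By (2.1) there is a *score* $S\in L^2(\nu_y)$ with
$$\langle\xi,dP_{t,s}f\rangle=\int Sf\,d\nu_y,\qquad\|S\|_2^2\le\frac1{2\tau}.$$
Lemma 4.2, applied to $B=\{\pm\sqrt\tau S>\lambda\}$, gives $\nu_y(B)\le\lambda^{-7/3}$. Hence
$$\|S\|_{9/4}\le C\tau^{-1/2}.\tag{4.1}$$

Let $S_l$ be the scores of an orthonormal basis. For a countably generated sub-$\sigma$-algebra $\mathcal Q$ of the Borel sets of $\mathcal X_s$, put
$$\mathcal I^{\mathcal Q}(y)=\sum_l\big\|\mathbb E_{\nu_y}[S_l\mid\mathcal Q]\big\|_2^2 .$$
Write $\mathcal I$ for the case of all Borel sets. Then $\mathcal I\le n/(2\tau)$ almost everywhere.

Let $\mathcal Q$ be a finite partition, with cell probabilities $v^i(y)$ under $\nu_y$ and entropy $H^{\mathcal Q}(y)$. Then $\mathcal I^{\mathcal Q}=\sum_i\Gamma(v^i)/v^i$, where $0/0=0$. Applying (2.3) to $\sum_i(v^i+\varepsilon)\log(v^i+\varepsilon)$ and letting $\varepsilon\to0$ yields
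$$H^{\mathcal Q}-P_{t,r}H^{\mathcal Q}=\int_r^tP_{t,q}\mathcal I^{\mathcal Q}\,dq,\qquad s<r<t.\tag{4.2}$$
In general, $\mathcal I^{\mathcal Q}$ is an increasing limit over finite partitions, and so is measurable. Refining the partition in (4.2), we obtain for $z=x_0$, and for $\mu_t$-a.e. $z\in\mathcal X_t$,
$$\int\operatorname{Ent}(\nu_y\mid\nu_z)\,d\nu_{z;r}(y)\le\frac n2\log\frac{t-s}{r-s}.\tag{4.3}$$
In particular, $\nu_y\ll\mu_s$ for $\mu_r$-a.e. $y$.

From now on put $\tau_j=2^{-j}$ and $t_j=s+\tau_j$, for large $j$. Let $Z_j\in\mathcal X_{t_j}$ and $Y\in\mathcal X_s$ form the Markov chain with kernels $\nu$ and marginals $\mu$. By (1.1) and martingale convergence,
$$\int f\,d\nu_{Z_j}\to f(Y)\quad\text{a.s.}\tag{4.4}$$
for bounded Borel $f$. The same holds for the chain started at any point.

**Lemma 4.3.** *If $d$ is adapted, then $\iint d\,d\nu_z\,d\nu_z\le C\sqrt{n\tau_j}$ for a.e. $z\in\mathcal X_{t_j}$.*

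*Proof.* Put $\|\rho\|_{\mathcal F}=\sup_{f\in\mathcal F}|\int f\,d\rho|$. As in [BG], (A1) and the variational formula for the entropy give
$$\|\nu_{Z_{i+1}}-\nu_{Z_i}\|_{\mathcal F}^2\le4\tau_i\operatorname{Ent}(\nu_{Z_{i+1}}\mid\nu_{Z_i}).$$
Start the chain at $z$, take square roots, and sum over $i\ge j$. By (4.3) and (4.4), $\mathbb E\|\delta_Y-\nu_z\|_{\mathcal F}\le C\sqrt{n\tau_j}$. The triangle inequality concludes. ∎

### 4.2. Heat kernels are almost Gaussian graphs

Fix an integer $k\le n$ and a compact set $K$ of times at which $\dim=k$ holds $\mu_t$-a.e. It suffices to prove the theorem at a.e. $s\in K$.

Put $\alpha=\frac1{40}$ and $\ell(t)=t-\max(K\cap(0,t])$. If $s\in K$ and $s<t$, then $t-s\ge\ell(t)$. So Fubini's theorem gives the Marcinkiewicz estimate
$$\int_K\int_s^{t_0}\Big(\frac{\ell(t)}{t-s}\Big)^\alpha\frac{dt}{t-s}\,ds\le\frac{t_0}\alpha .$$
Fix $s\in K$ at which the inner integral is finite and $\beta_u$ is differentiable for all tuples from $\mathcal U$ started before $s$. Let $\omega_j$ be the part of the inner integral over $(s,t_j)$, so that $\omega_j\to0$.

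As $u$ ranges over these $k$-tuples, the sets $U=\{y\in\mathcal X_s:|A(y)-\mathrm{Id}|<\frac14\}$ cover $\mu_s$-almost every point. Fix one such $u$. Constants may depend on it. With $\theta$ as in Section 2.3, put for $z\in\mathcal X_{t_j}$
$$\gamma_z=\mathcal N\big(u(z),2\tau_jA(z)\big),\qquad\Theta(z)=\sum_{i\ge j}P_{t_j,t_i}(\theta^\alpha)(z).$$
Since $\mathbb E\theta(Z_j)=\beta_u(s)-\beta_u(t_j)=O(\tau_j)$, we have
$$\sum_j\mathbb E\Theta(Z_j)<\infty,\qquad A(Z_j)\to A(Y)\ \text{ a.s.}\tag{4.5}$$
For Borel $B\subset\mathcal X_s$, let $h_B(z)$ be the conditional entropy of $1_B$ given $u$ under $\nu_z$. Norms of measures are total variation norms.

**Lemma 4.4.** *For a.e. $z\in\mathcal X_{t_j}$ with $|A(z)-\mathrm{Id}|\le\frac12$, and all $B$,*
$$\Big\|\gamma_z-\int\gamma_y\,d\nu_{z;t_{j+1}}(y)\Big\|\le C\theta(z)^\alpha,\qquad h_B(z)-P_{t_j,t_{j+1}}h_B(z)\le C\big(\theta(z)^\alpha+\omega_j-\omega_{j+1}\big).$$

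*Proof.* **Step 1.** Replacing $A(y)$ by $A(z)$ changes $\gamma_y$ by at most $C|A(y)-A(z)|$. For a Borel function $|g|\le1$ on $\mathbb R^k$, let
$$F(q,a)=\int g\,d\mathcal N\big(a,2(q-s)A(z)\big).$$
Then $\partial_qF=A_{ij}(z)F_{ij}$, and $|F_{ij}|\le C/\tau_j$ on $[t_{j+1},t_j]$. By (2.3) and (2.7), the first norm is at most $C\theta(z)^{1/2}$. This suffices because $\theta$ is bounded.

**Step 2.** Write $\mathcal I^u=\mathcal I^{\sigma(u)}$. We claim that for a.e. $t>s$ and $\mu_t$-a.e. $y$ with $|A(y)-\mathrm{Id}|\le\frac34$,
$$\mathcal I(y)-\mathcal I^u(y)\le\frac C\tau\Big(\Big(\frac{\ell(t)}\tau\Big)^\alpha+\theta(y)^\alpha\Big),\qquad\tau=t-s.\tag{4.6}$$
We may assume $\ell(t)\le\tau/2$. Let $|f|\le1$ and $\mathbb E_{\nu_y}[f\mid u]=0$. The form $\operatorname{Cov}_{t,s}/(2\tau)-\Gamma(P_{t,s}\cdot,P_{t,s}\cdot)$ is non-negative, and it is at most $\theta(y)$ on each $u^i$. Since $\operatorname{Cov}_{t,s}(f,u)(y)=0$, we get
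$$|\Gamma(P_{t,s}f,u)(y)|^2\le C\theta(y)/\tau.$$

Apply Lemma 2.3 with $r=s+\tau/2$, $q=t-\ell(t)$ and $L^2=1/\tau$. As $q\in K$, we have $\nu_{y;q}(\dim>k)=0$ for a.e. $y$. Thus
$$\Gamma(P_{t,s}f)(y)\le P_{t,q}\Gamma(P_{q,s}f)(y)\le\frac C\tau\Big(\frac{\ell(t)}\tau+\theta(y)^{1/4}\Big).$$
By duality, the same bound holds for $\|X\|_1^2$, where $X=S_l-\mathbb E_{\nu_y}[S_l\mid u]$. Now (4.6) follows from (4.1) and $\|X\|_2^2\le\|X\|_1^{1/5}\|X\|_{9/4}^{9/5}$, summed over at most $n$ indices.

**Step 3.** Let finite partitions $\mathcal Q$ increase to $\sigma(u)$. Subtract (4.2) for $\mathcal Q$ from (4.2) for $\mathcal Q\vee\sigma(B)$. In the limit,
$$h_B(z)-P_{t_j,t_{j+1}}h_B(z)\le\int_{t_{j+1}}^{t_j}P_{t_j,t}(\mathcal I-\mathcal I^u)(z)\,dt.$$
By (2.7), the set $\{|A-\mathrm{Id}|>\frac34\}$ has $\nu_{z;t}$-measure at most $16\theta(z)$. On it we use $\mathcal I\le n/(2\tau)$. Elsewhere we use (4.6) and $P_{t_j,t}(\theta^\alpha)\le\theta^\alpha$. ∎

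**Proposition 4.5.** *For a.e. $z\in\mathcal X_{t_j}$ with $|A(z)-\mathrm{Id}|\le\frac14$,*
$$\|u_*\nu_z-\gamma_z\|\le C_1\Theta(z).$$
*Moreover, $u$ is injective on a Borel set $E_z\subset\mathcal X_s$ with $\nu_z(E_z)\ge1-C(\Theta(z)+\omega_j)$.*

*Proof.* Start the chain at $z$ and stop it when $|A(Z_i)-\mathrm{Id}|>\frac12$. By (2.7), it is ever stopped with probability at most
$$4\sum_i\mathbb E|A(Z_{i+1})-A(Z_i)|\le C\Theta(z).$$
Summing Lemma 4.4 along the stopped chain therefore gives, for all $i\ge j$,
$$\|\gamma_z-\mathbb E\gamma_{Z_i}\|\le C\Theta(z),\qquad h_B(z)\le\mathbb Eh_B(Z_i)+C(\Theta(z)+\omega_j).$$
By (4.4), $\mathbb E\gamma_{Z_i}\to u_*\nu_z$ weakly, which proves the first claim. Also, $h_B(Z_i)$ is at most the binary entropy of $\nu_{Z_i}(B)$, which tends to zero. So $h_B(z)\le C(\Theta(z)+\omega_j)$ for every $B$.

Identify $\mathcal X_s$, as a Borel space, with a subset of $[0,1]$. Let $m(a)$ be the smallest median of $\nu_z$ conditioned on $u=a$. The sets $B_\pm=\{y:\pm(y-m(u(y)))>0\}$ have conditional probabilities at most $\frac12$. The binary entropy of $p\le\frac12$ is at least $p$, so $\nu_z(B_\pm)\le h_{B_\pm}(z)$. Take $E_z=\{y:y=m(u(y))\}$. ∎

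### 4.3. Proof of Theorem 1.3

Let $d$ be any adapted distance on $\mathcal X_s$.

**Step 1: Injectivity.** Let $U'\subset U$ be a Borel set with $\mu_s(U')>0$. On the event $\{Y\in U'\}$, Proposition 4.5 applies to $z=Z_j$ for large $j$, by (4.5). Moreover $\Theta(z)\to0$, $\nu_z(U')\to1$ and $\nu_z\ll\mu_s$. It follows that $u(U')$ is not Lebesgue null, and that $\mu_s(U'\cap E_z)>0$.

So $u_*(\mu_s|_U)$ is absolutely continuous. By exhaustion and Lusin's theorem, almost all of $U$ is covered by countably many compact sets $E\subset U$ on which $u$ is injective and $A$ is continuous. This settles the case $k=0$. Otherwise fix such an $E$. Let $\varphi=(u|_E)^{-1}$, which is continuous, and let $\rho$ be the density of $u_*(\mu_s|_E)$.

**Step 2: Good kernels at all scales.** Let $\mathcal Z_j^\eta$ be the set of $z\in\mathcal X_{t_j}$, outside the null sets above, with
$$|A(z)-\mathrm{Id}|\le\tfrac14,\qquad C_1\Theta(z)\le\eta,\qquad\nu_z(E)\ge1-\eta.$$
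We claim that for a.e. $a$ with $\rho(a)>0$ there is an integer $R\ge1$ with the following property. For every rational $\eta>0$ and all large $j$,
$$\text{some }z_j\in\mathcal Z_j^\eta\text{ satisfies }|u(z_j)-a|\le R\sqrt{\tau_j}.\tag{4.7}$$

Let $\rho_j$ be the density of the law of $u(Y)$ restricted to the event $\{Y\in E,\ Z_i\in\mathcal Z_i^\eta\text{ for all }i\ge j\}$. By (4.4) and (4.5), $\rho_j\uparrow\rho$ a.e. The measures
$$e_j=\int_{\mathcal Z_j^\eta}|u_*\nu_z-\gamma_z|\,d\mu_{t_j}(z)$$
have summable masses. Put $G_j=\mathcal N(0,\tau_j\mathrm{Id})$. Then $e_j*G_j$, and the density of the absolutely continuous part of $e_j$, both tend to zero a.e.

If (4.7) fails, then $\gamma_z(a)\le Ce^{-cR^2}(\gamma_z*G_j)(a)$ for all $z\in\mathcal Z_j^\eta$. In that case
$$\rho_j(a)\le\int_{\mathcal Z_j^\eta}\gamma_z(a)\,d\mu_{t_j}(z)+o(1)\le Ce^{-cR^2}\sup_i\,(u_*\mu_s*G_i)(a)+o(1).$$
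The supremum is finite a.e. by the Hardy–Littlewood theorem. Choosing $R$ large proves the claim.

**Step 3: The inverse is Lipschitz.** Given $R$, choose a rational $\eta\in(0,\frac12)$ so small that $\int\min(\gamma_z,\gamma_{z'})>6\eta$ whenever
$$z\in\mathcal Z_j^\eta,\qquad z'\in\mathcal Z_j^\eta\cup\mathcal Z_{j+1}^\eta,\qquad|u(z)-u(z')|\le3R\sqrt{\tau_j}.\tag{4.8}$$
By Lemma 4.3 and Markov's inequality, each $z\in\mathcal Z_j^\eta$ has a centre $c(z)\in E$ with
$$\int d(c(z),\cdot)\,d\nu_z\le C\sqrt{\tau_j},\qquad|u(c(z))-u(z)|\le C\sqrt{\tau_j}.$$
The set $B_z=\{y\in E:d(c(z),y)\le C\sqrt{\tau_j}/\eta\}$ then satisfies $\gamma_z(u(B_z))\ge1-3\eta$. Under (4.8), the images $u(B_z)$ and $u(B_{z'})$ must meet. Since $u$ is injective on $E$, so do $B_z$ and $B_{z'}$. Hence $d(c(z),c(z'))\le C_R\sqrt{\tau_j}$.

Let $a,a'\in u(E)$ satisfy (4.7) for all $j\ge j_0$, with points $z_j,z'_j$. Suppose $\sqrt{\tau_{j+1}}<|a-a'|\le\sqrt{\tau_j}$ for some $j\ge j_0$. Chaining gives $d(c(z_i),c(z'_i))\le C_R|a-a'|$ for all $i\ge j$. The centres converge to $\varphi(a)$ and $\varphi(a')$, and $d$ is lower semicontinuous. Therefore
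$$d(\varphi(a),\varphi(a'))\le C_R|a-a'|.$$
Split $u(E)$ according to $R$ and $j_0$, subdivide into sets of small diameter, and take closures. Together with (A2), this covers almost all of $E$ by countably many compact sets $E'$ on which $u$ is bi-Lipschitz.

**Step 4: The charts are Euclidean.** We use two facts about a Lipschitz map $\mathbb R^k\to\ell^\infty$, from [Ki, AK]. At a.e. point it has a metric differential, which is the supremum of the absolute values of the differentials of its coordinates. The set where this is a norm splits into countably many Borel pieces, on each of which the map is $(1+\varepsilon)$-bi-Lipschitz for a fixed norm $\varepsilon$-close to the metric differential.

Embed $E'$ isometrically in $\ell^\infty$ by means of $\mathcal F$, and extend $\varphi|_{u(E')}$ to a Lipschitz map on $\mathbb R^k$. Let $a$ be a density point of $u(E')$ at which the first fact and Step 2 hold. Put $A_0=A(\varphi(a))$.

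Choose $z_j$ as in (4.7), with $\eta=\eta_j\to0$. Then $\nu_{z_j}(E')\to1$. By (2.7) and the continuity of $A$ on $E$, also $A(z_j)\to A_0$. Let $f\in\mathcal F$ and let $\lambda$ be the differential of $f\circ\varphi$ at $a$. Under $\nu_{z_j}$, the variables $(f-f(\varphi(a)))/\sqrt{\tau_j}$ converge in law along a subsequence to a Gaussian of variance $2\lambda\cdot A_0\lambda$. Their variances are at most $2$ by (A1). So $\lambda\cdot A_0\lambda\le1$.

The metric differential is therefore at most $v\mapsto|A_0^{-1/2}v|$. The reverse inequality is (A2), applied to linear combinations of the $u^i$. The second fact and inner regularity now give the required charts. ∎

## 5. Examples

**Example 5.1 (Prescribed dimension).** Let $k:I\to\{0,\dots,n\}$ be lower semicontinuous. Put
$$\delta_m(t)=\min\{1,\operatorname{dist}(t,\{k<m\})\},\qquad\rho_m=\exp\Big(-\int_s^t\frac{dq}{\delta_m(q)}\Big)\quad(s<t).$$
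Thus $\rho_m=0$ unless $k\ge m$ on all of $[s,t]$. Define
$$\mathcal X_t=\mathbb R^{k(t)},\qquad\nu_{x;s}=\bigotimes_{m\le k(s)}\mathcal N(\rho_mx_m,1-\rho_m^2).$$
This is a product of time-changed Ornstein–Uhlenbeck processes. Formulas (2.2) and (2.3) hold with $\Gamma(f)=\sum_m(\partial_mf)^2/\delta_m$.

Since $\partial_mP_{t,s}=\rho_mP_{t,s}\partial_m$ and $\rho_m^2\delta_m(s)\le\delta_m(t)$, we have $\Gamma(P_{t,s}f)\le P_{t,s}\Gamma(f)$. This gives (I) and (II), as in the smooth case of Section 6.1. The dimension at time $t$ is $k(t)$. This flow is a continuum version of the collapsing and spawning products in [EK].

**Example 5.2 (Partial collapse).** Let $K\subset I$ be a self-similar Cantor set of any dimension less than $1$. Choose $a\in(0,1)$ so that $\delta=\operatorname{dist}(\cdot,K)$ satisfies $\int_I\delta^{-2a}<\infty$. Let $\delta_i>\delta$ be smooth $1$-Lipschitz functions converging uniformly to $\delta$.

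On $S^1$, put $\phi(x)=c\,e^{-1/\sin x}$ for $0<x<\pi$, and $\phi=0$ elsewhere. For small $c$, we have $|\phi''|\le1$ and $|\phi'|+|\phi''|\le C\phi^{1-a}$. On $S^1\times S^2$ consider
$$g^i_t=\lambda\,dx^2+w\,g_{S^2},\qquad w=\delta_i(t)+\phi(x),\qquad\lambda=1+2C\int_0^t\delta_i^{-a}.$$
The super Ricci flow inequality reads
$$\partial_tw\ge-2+\frac{w_{xx}}\lambda,\qquad\partial_t\lambda\ge\frac{2w_{xx}}w-\frac{w_x^2}{w^2},$$
and both conditions hold.

Take $SO(3)$-invariant conjugate heat flows. The drift of the coordinate $x$ is at most $C\delta^{-a}\in L^2(I)$. By Girsanov's theorem, its limiting law is equivalent to Lebesgue measure at every time. For $t\notin K$, the limit slice is a smooth $3$-manifold. For $t\in K$, it consists of a three-dimensional part and an arc, both of positive measure.

## 6. Limits of smooth and discrete super Ricci flows

Both dimension bounds rest on the following criterion.

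**Lemma 6.1.** *Let $x\in\mathcal X_t$. Suppose that for all tuples $u$ of continuous heat flows, and all later times $s<r<t$ with $s,r$ in a fixed dense set,*
$$\operatorname{Var}_{t,r}(u)(x)\le n\int_r^tP_{t,q}\|\operatorname{Cov}_{q,s}(u)\|_{\mathrm{op}}(x)\,\frac{dq}{q-s}.\tag{6.1}$$
*Then $\dim(x)\le n$.*

*Proof.* If $m\le\dim(x)$, choose $u$ with $\Gamma(u)(x)=\mathrm{Id}_m$. Divide by $2(t-r)$ and let $r\uparrow t$. The entries of $\operatorname{Cov}_{\cdot,s}(u)$ are test functions, so $m\le n\|\operatorname{Cov}_{t,s}(u)(x)\|_{\mathrm{op}}/(2(t-s))$. Let $s\uparrow t$. ∎

### 6.1. Smooth flows

Let $(\mathcal X,\mu)$ be an $\mathbb F$-limit of super Ricci flows $(\mathcal X^i,\mu^i)$ on closed $n$-manifolds, equipped with conjugate heat flows. We use the following facts from [B1].

- The slices are complete and separable, $\mu_t$ has full support, and $P_{t,s}$ does not increase Lipschitz constants.
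- Let $\Phi$ be the distribution function of $\mathcal N(0,2)$ and $0\le f\le1$. Then $\Phi^{-1}(P_{t,s}f)$ is $(t-s)^{-1/2}$-Lipschitz, unless $P_{t,s}f\equiv0$ or $1$. In particular, each $\nu_{x;s}$ with $s<t$ is equivalent to $\mu_s$.
- We have $\iint d_s^2\,d\nu_{x;s}\,d\nu_{x;s}\le H_n(t-s)$.
- Along a subsequence, there is a set $I'$ of times of full measure with the following property. For $t\in I'$, there are isometric embeddings of $\mathcal X^i_t$ and $\mathcal X_t$ in a common space and couplings $q^i_t$ of $\mu^i_t$ and $\mu_t$. They satisfy $\int W_1(\nu^i_{x';s},\nu_{x;s})\,dq^i_t(x',x)\to0$ for all $s\le t$ in $I'$.

*Proof of Theorem 1.4(1).* **Step 1.** On a smooth flow, the gradient estimate gives (I). It also gives $|\nabla u_r|^2\le\|f\|_\infty^2/(2(r-s))$, and then (2.3) yields (II) with $C=3$. The inequality in (A1) holds for $1$-Lipschitz $f$, as in Lemma 4.1. Finally, (6.1) follows from (2.1), (2.2) and $\operatorname{tr}\Gamma(u)\le n\|\Gamma(u)\|_{\mathrm{op}}$.

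**Step 2.** Let $g$ be bounded and Lipschitz on $\mathcal X_r$, with $r\in I'$. For uniformly bounded $g^i$, write $g^i\to g$ if $\int|g^i(x')-g(x)|\,dq^i_r\to0$. Extensions $\bar g$ of $g$ to the common spaces, with the same bounds, converge to $g$ in this sense. They satisfy
$$|P^i_{t,r}\bar g(x')-P_{t,r}g(x)|\le\operatorname{Lip}(g)\,W_1(\nu^i_{x';r},\nu_{x;r}).$$
Since $P^i_{t,r}$ is an $L^1$-contraction, $g^i\to g$ implies $P^i_{t,r}g^i\to P_{t,r}g$ for $t\in I'$. The convergence is also preserved by Lipschitz compositions. So all inequalities of Step 1 pass to the limit for Lipschitz data and times in $I'$. By continuity they hold at every point.

The third fact gives $\operatorname{Var}_{q',q}(g)\le H_n\operatorname{Lip}(g)^2(q'-q)$. This proves (1.1) for Lipschitz data. It also extends (I), (II) and (A1) to all times: restart the heat flow at $s'\downarrow s$, approximate the intermediate times, and integrate against $\nu_{x;t'}$ with $t'\uparrow t$, always within $I'$. Approximation in $L^2(\nu_{x;s})$ extends (1.1), (I) and (II) to Borel data. Lemma 6.1 gives $k\le n$.

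**Step 3.** It remains to check (A2). Let $x,y\in\mathcal X_t$, $L=d\nu_{y;s}/d\nu_{x;s}$ and $h=d_t(x,y)/\sqrt{t-s}$. For $c>0$,
$$\int(L-c)_+\,d\nu_{x;s}=\sup_B\big(\nu_{y;s}(B)-c\,\nu_{x;s}(B)\big)\le\sup_a\big(\Phi(a+h)-c\,\Phi(a)\big).$$
The right side is the same quantity for two Gaussians of variance $2$ whose means differ by $h$. Integrating in $c$ gives $\int L^2\,d\nu_{x;s}\le e^{h^2/2}$. Hence
$$|u(y)-u(x)|^2\le(e^{h^2/2}-1)\operatorname{Var}_{t,s}(u)(x).$$
Let $y\to x$ and then $s\uparrow t$. ∎

### 6.2. Weighted graphs

Let $(\mathcal X^i_t,Q^i_t,\pi^i_t)$ be discrete super Ricci flows in the sense of [EK]. They are finite reversible Markov chains whose vertices may collapse and spawn at finitely many times. With $\Lambda$ the logarithmic mean, put
$$\mathsf G_t(\mu,\psi)=\frac12\sum_{x,y}|\psi(y)-\psi(x)|^2\,\Lambda\big(\mu(x)Q_t(x,y),\mu(y)Q_t(y,x)\big).$$
The defining gradient estimate is
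$$\mathsf G_t(\mu,P_{t,s}\psi)\le\mathsf G_s(\mu P_{t,s},\psi).\tag{6.2}$$

We also use the description of singular times in [EK, Section 3.3]. Heat flows are continuous across them. Backwards in time, the masses of spawned vertices are added, and the mass of a collapsed vertex is divided in proportion to $\pi$.

Let $Q^i_*$ be the infimum of all positive rates, and put
$$N^i=1+\sup_{t,x}\log\frac1{\pi^i_t(x)}+\int_I\max_x|\partial_t\log\pi^i_t(x)|\,dt.$$
A space-time $\mathcal X$ is a *diffusive limit* of these flows if $N^i/Q^i_*\to0$ and there are maps $\iota:\mathcal X^i_t\to\mathcal X_t$ such that:

- every $x\in\mathcal X_t$ is a limit of points $\iota(x^i)$;
- $\iota_*\nu^i_{x^i;s}\to\nu_{x;s}$ weakly whenever $\iota(x^i)\to x$.

For the usual discretizations with mesh $\epsilon$, $Q_*$ is of order $\epsilon^{-2}$ and $N$ is of order $\log(1/\epsilon)$. No upper bound on the rates is imposed.

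*Proof of Theorem 1.4(2).* Write $g^i\to g$ if the $g^i$ are uniformly bounded, $g$ is continuous, and $g^i(y^i)\to g(y)$ whenever $\iota(y^i)\to y$. This convergence is preserved by continuous compositions and, by tightness, by the propagators. It suffices to prove (I) and (II) for continuous $f$ with $|f|\le1$.

Let $u=P^i_{\cdot,s}(f\circ\iota)$. We drop the index $i$ and work at times $\ge s'$, for a fixed $s'>s$.

**Step 1: Convexity.** Put $g_q(y)=\sum_{y'}Q_q(y,y')|u(y')-u(y)|^2$. Then $\operatorname{Var}_{t,r}(u)=\int_r^tP_{t,q}g_q\,dq$. Since $\Lambda$ is at most the arithmetic mean, (6.2) gives the reverse Poincaré inequality of [EK]:
$$2(q-s)\,\mathsf G_q(\mu,u)\le\int\operatorname{Var}_{q,s}(u)\,d\mu.\tag{6.3}$$
Take $\mu$ uniform on an edge. This shows that squared increments of $u$ along edges are at most $\epsilon^2=((s'-s)Q_*)^{-1}$.

Fix $x\in\mathcal X^i_t$ and put $\nu_q=\nu_{x;q}$. For each ordered pair $y\ne y'$, write $a=\nu_q(y)Q_q(y,y')$ and $a'=\nu_q(y')Q_q(y',y)$. Let
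$$\mathcal J_q=\frac12\sum(a-a')\log\frac a{a'}.$$
Between singular times,
$$\partial_q\operatorname{Ent}(\nu_q\mid\pi_q)=\mathcal J_q-\int\partial_q\log\pi_q\,d\nu_q .$$
The entropy does not increase when a singular time is crossed backwards. Hence $\int\mathcal J_q\,dq\le N$. Since
$$0\le\frac{a+a'}2-\Lambda(a,a')\le\frac12(\sqrt a-\sqrt{a'})^2\le\frac18(a-a')\log\frac a{a'},$$
we obtain
$$0\le\operatorname{Var}_{t,r}(u)(x)-2\int_r^t\mathsf G_q(\nu_q,u)\,dq\le\epsilon^2N\to0,\tag{6.4}$$
uniformly in $x,r,t$. The integrand is non-increasing in $q$ by (6.2). This proves (I) in the limit.

**Step 2: Fourth moments.** Take $s'=(s+r)/2$. By Step 1,
$$\operatorname{Var}_{q,r}(u)\le V:=2\,\frac{t-r}{r-s}+o(1)$$
at all points and for all $q\in[r,t]$. Run the chain $\xi_q$ backwards from $x$. Then $w_q=u(\xi_q)-u(x)$ is a martingale. The variable $B=\int_r^tg_q(\xi_q)\,dq$ satisfies $\mathbb EB\le V$ and, by the Markov property, $\mathbb EB^2\le2V^2$.

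We have $(w+h)^4-w^4-4w^3h\le8w^2h^2+3h^4$. Dynkin's formula therefore gives
$$\mathbb Ew_r^4\le\mathbb E\int_r^t(8w_q^2+3\epsilon^2)g_q(\xi_q)\,dq\le8\,\mathbb E[w_r^2B]+3\epsilon^2V.$$
By Cauchy–Schwarz, $\mathbb Ew_r^4\le128V^2+o(1)$. This proves (II).

**Step 3: Dimension.** Let $u$ be vector-valued, and suppose that the degrees are at most $n$. For an edge $\{y,y'\}$, apply (6.3) to the measure $\nu_q(y)\delta_y+\nu_q(y')\delta_{y'}$ and to the component of $u$ in the direction $u(y')-u(y)$. With $W=\|\operatorname{Cov}_{q,s}(u)\|_{\mathrm{op}}$, this gives
$$2(q-s)\,|u(y')-u(y)|^2\Lambda(a,a')\le\nu_q(y)W(y)+\nu_q(y')W(y').$$
Summing over edges yields $2(q-s)\,\mathsf G_q(\nu_q,u)\le n\,P_{t,q}W(x)$. By (6.4), the limit satisfies (6.1), and Lemma 6.1 applies. ∎
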